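\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\discsym}{\operatorname{disc-sym}}

\title[Rank and class of large finite transformation groups]
{Rank and nilpotency class of large finite groups acting on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S17, 54H15, 20D15, 55P62}

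\begin{document}

\begin{abstract}
Let $X$ be a connected $n$-dimensional topological manifold with finitely
generated homology. We prove that every finite group acting effectively on $X$
has a nilpotent subgroup of bounded index and of rank at most $n$. This bound is
optimal. In particular the discrete degree of symmetry of $X$ is at most $n$,
which answers a question of Mundet i Riera. A compact manifold attaining the
bound is a homology torus, and it is a torus if its fundamental group is
residually finite. For free actions, and for smooth actions on compact
manifolds, we also bound the nilpotency class in terms of $n$. No absolute bound
on the class exists, even for free smooth actions on highly connected closed
manifolds. This answers in the negative a question of Csik\'os, Pyber and
Szab\'o.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
This paper studies the structure, up to subgroups of bounded index, of the
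finite groups that act on a given manifold. Manifolds are topological and second
countable, and may be noncompact or have boundary. Actions are continuous. As in
\cite{M1}, we say that a conclusion holds for {\it almost every} finite group
acting on $X$ in a specified way if each such group has a subgroup which
satisfies the conclusion and whose index is bounded in terms of $X$ alone. The
{\it rank} $\rk G$ of a finite group $G$ is the least $r$ such that every
subgroup of $G$ can be generated by $r$ elements.

Let $X$ be a connected $n$-manifold with finitely generated homology. Mundet i
Riera proved that almost every finite group acting effectively on $X$ is abelian
of rank at most $n/2$, provided that $\chi(X)\neq 0$ or that each element of the
group fixes some point \cite[Theorems 1.3, 1.6]{M1}. For homology spheres he
obtained the same result with $(n+1)/2$ in place of $n/2$
\cite[Theorem 1.4]{M1}. Our aim is to find what these theorems become when the
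hypotheses on $X$ and on the action are removed. We begin with the rank.

\begin{theorem}
\label{thm:rank}
Let $X$ be a connected $n$-manifold with $H_*(X;\ZZ)$ finitely generated. Almost
every finite group acting effectively on $X$ is nilpotent of rank at most $n$.
\end{theorem}

Nilpotency is the theorem of Csik\'os, Pyber and Szab\'o \cite{CPS2}. The new
part is the bound on the rank, which is attained by the torus $T^n$. It comes
from a finer inequality involving the stabilizers. If $P$ is a finite $p$-group
and $q>1$ is a power of $p$, let $\rk_qP$ be the largest $m$ such that
$(\ZZ/q)^m$ is a section (a quotient of a subgroup) of $P$. Thus $\rk_pP=\rk P$.

\begin{theorem}
\label{thm:stabilizers}
Let $X$ be a connected $n$-manifold with $H_*(X;\ZZ)$ finitely generated. There
is a constant $C$ such that, for every prime power $q=p^k>C$, every finite
$p$-group $P$ acting effectively on $X$, and every $x\in X$,
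$$\rk_qP+\rk_qP_x\leq n.$$
\end{theorem}

When $x$ is a fixed point this gives the bound $n/2$ of \cite{M1}. Equality
holds for the $q$-torsion of $T^{a+b}$ acting in the standard way on
$T^a\times(S^2)^b$, for any $a$ and $b$.

For abelian groups the threshold can be made explicit. We write
$b_p(Y)=\sum_i\dim H^i(Y;\FF_p)$.

\begin{theorem}
\label{thm:abelian}
Let $X$ be a connected $n$-manifold and let $q>b_p(X)$ be a power of a prime
$p$. If $(\ZZ/q)^m$ acts effectively on $X$, then $m\leq n$.
\end{theorem}

The strict inequality $q>b_p(X)$ is needed, since $(\ZZ/2)^{n+1}$ acts
effectively on $S^n$. The {\it discrete degree of symmetry} $\discsym(X)$ is the
largest $m\geq 0$ such that $(\ZZ/r)^m$ acts effectively on $X$ for arbitrarily
large $r$. A large integer has a large prime power divisor, so Theorem
\ref{thm:abelian} gives
$$\discsym(X)\leq\dim X$$
for every connected $X$ with finitely generated homology. The next theorem
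describes the case of equality.

\begin{theorem}
\label{thm:equality}
Let $X$ be a compact connected $n$-manifold with $\discsym(X)=n\geq1$. Then $X$
is closed and orientable, $H^*(X;\ZZ)\simeq H^*(T^n;\ZZ)$ as rings, the
universal abelian cover of $X$ is acyclic, and all finite quotients of
$\pi_1(X)$ are abelian. If $\pi_1(X)$ is residually finite or virtually
solvable, then $X$ is homeomorphic to $T^n$.
\end{theorem}

We now turn to what replaces commutativity.

\begin{theorem}
\label{thm:class}
For each $n$ there is a number $c(n)$ with the following property. Let $X$ be a
connected $n$-manifold with $H_*(X;\ZZ)$ finitely generated. Almost every finite
group acting freely on $X$ is nilpotent of class at most $c(n)$. If $X$ is
smooth and compact, the same holds for almost every finite group acting smoothly
and effectively on $X$.
\end{theorem}

For $c\geq2$ and a prime $p\geq c$, let $G_{c,p}=(\ZZ/p)^c\rtimes\ZZ/p$, where a
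generator of $\ZZ/p$ acts as a single unipotent Jordan block. This group has
order $p^{c+1}$ and class $c$.

\begin{theorem}
\label{thm:examples}
For any $c\geq2$ and $\ell\geq1$ there is a closed, smooth, $\ell$-connected
manifold on which $G_{c,p}$ acts smoothly and freely for every sufficiently
large prime $p$.
\end{theorem}

Proper subgroups of $G_{c,p}$ have index at least $p$. Hence $c(n)$ cannot be
replaced by a constant in Theorem \ref{thm:class}.

\subsection{Jordan property}
A group is {\it Jordan} if its finite subgroups have abelian subgroups of
bounded index. Ghys asked whether diffeomorphism groups of closed manifolds are
Jordan. The first counterexample was $T^2\times S^2$, on which arbitrarily large
Heisenberg groups act \cite{CPS1}. After proving that almost every finite group
acting effectively on a compact manifold is nilpotent, Csik\'os, Pyber and
Szab\'o asked whether, for smooth actions, the class can be taken to be $2$
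\cite[Question 1.5]{CPS2}. The answer is yes in dimension four \cite{MS}, and
also for birational transformation groups \cite{Guld}. D.~R.~Szab\'o showed that
all groups of class at most $2$ and bounded rank do act on a single manifold
\cite{Sz}.

Theorem \ref{thm:examples} with $c=3$ shows that the answer is no in general.
Theorem \ref{thm:class} shows that the statement becomes true if $2$ is replaced
by a function of the dimension. Theorem \ref{thm:examples} also shows that no
amount of connectivity can replace the hypothesis $\chi(X)\neq0$ in
\cite[Theorem 1.3]{M1}. We do not know the optimal value of $c(n)$, nor whether
Theorem \ref{thm:class} extends to actions that are neither free nor smooth.

\subsection{Discrete degree of symmetry}
Mundet i Riera asked whether $\discsym(X)\leq n$ for every closed connected
$n$-manifold, and whether equality forces $X$ to be a torus
\cite[Question 1.1]{M2}; see also \cite{M1,M3}. The best general bound was
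$3n/2$ \cite[Theorem 1.2]{M2}. The bound $n$ was known for free actions, by a
theorem of Carlsson and Baumgartner \cite[Theorem 1.4.14]{AP}, and for special
classes of manifolds. These include manifolds with a map of nonzero degree to
$T^n$ \cite{M2}, manifolds of dimension at most three \cite{M3}, weakly
Lefschetz cohomologically symplectic manifolds \cite{M4}, and many aspherical
manifolds \cite{Da}.

Theorem \ref{thm:abelian} settles the first question. Theorem
\ref{thm:equality} answers the second one only in part: it remains open when
$\pi_1(X)$ is not residually finite. The new step in Theorem \ref{thm:equality}
is that equality forces a map of nonzero degree to $T^n$, after which the
results of \cite{M2} apply.

The theorem of Carlsson and Baumgartner requires the action on mod $p$
cohomology to be trivial, which is hard to ensure on a fixed point set. We
replace this condition by a bound on the size of the cohomology, which fixed
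point sets inherit by Smith theory.

\subsection{Some tools}
Cohomology means sheaf cohomology. When convenient we assume that $X$ has no
boundary. This loses nothing, because attaching an open collar preserves the
homotopy type and every action extends over the collar \cite[Lemma 1.9]{M1}.

Let a finite $p$-group $H$ act on a manifold $X$ without boundary. Smith theory
says that $b_p(X^H)\leq b_p(X)$ and that the components of $X^H$ are
$\FF_p$-cohomology manifolds \cite[Chapters III, V]{Bo}. Cohomological dimension
is a local notion \cite[\S II.16]{Br2}. So if a finite group $N$ acts freely on
a union $Y$ of components of dimension at most $f$, then $H^i(Y/N;\FF_p)=0$ for
$i>f$.

The following consequence of the work of Dotzel and Hamrick \cite{DH} is
established in the proof of \cite[Theorem 3.2]{M1}.

\begin{lemma}
\label{lem:linear}
Let a finite $p$-group $H$ act effectively on a connected $n$-manifold $X$
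without boundary, and let $x\in X^H$. There is a faithful $n$-dimensional real
representation $V$ of $H$ such that $\dim V^K=\dim_xX^K$ for all $K\leq H$.
\end{lemma}

\begin{theorem}
\label{thm:tools}
Let $X$ be a manifold with $H_*(X;\ZZ)$ finitely generated.
\begin{enumerate}
\item Almost every finite group acting on $X$ acts trivially on $H_*(X;\ZZ)$ and
on $H^*(X;\ZZ)$ (Minkowski; see \cite[Lemma 1.1]{M1}).
\item The finite groups acting effectively on $X$ have bounded rank
\cite[Theorem 1.8]{CMPS}.
\item There is a constant $C_1$ such that, for every prime $p$, every finite
$p$-group acting on $X$ has a subgroup of index at most $C_1$ whose action has
at most $C_1$ distinct stabilizers \cite[Theorem 1.3]{CMPS}.
\item Almost every finite group acting effectively on $X$ is nilpotent
\cite[Theorem 1.4]{CPS2}.
\end{enumerate}
\end{theorem}

Part (4) is used only in Theorems \ref{thm:rank} and \ref{thm:class}, to reduce
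them to $p$-groups. The next result follows from \cite[Theorem 1.2]{Sy}.

\begin{theorem}[Symonds]
\label{thm:Symonds}
If $N$ is a finite $p$-group of rank at most $r$, then $\dim H^i(N;\FF_p)$ is
bounded in terms of $i$ and $r$, independently of $p$.
\end{theorem}

We write $\cE(B)$ for the group of homotopy classes of homotopy
self-equivalences of a space $B$. The following is \cite[Theorem 10.3]{Su}; see
also \cite{Wi}.

\begin{theorem}[Sullivan, Wilkerson]
\label{thm:SW}
Let $B$ be a simply connected finite complex. Then $\cE(B_\QQ)$ is the group of
rational points of a linear algebraic group, a quotient of the automorphism
group of the minimal model of $B$. The morphism $\cE(B)\to\cE(B_\QQ)$ has finite
kernel, and its image is an arithmetic subgroup.
\end{theorem}

\subsection{Contents}
Section \ref{s:free} treats free actions of $(\ZZ/q)^m$, and Section
\ref{s:sections} extends the resulting bound to arbitrary $p$-groups. Section
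\ref{s:unipotent} studies the action of a freely acting $p$-group on its abelian
normal subgroups. Section \ref{s:twisted} contains the construction behind
Theorem \ref{thm:examples}. The theorems are proved in Section \ref{s:proofs}.

\section{Free actions of finite abelian $p$-groups}
\label{s:free}

Let $q$ be a power of $p$ and let $A=(\ZZ/q)^m$ with $m\geq1$. The group algebra
of $A$ is
$$R=\FF_p[x_1,\dots,x_m]/(x_1^q,\dots,x_m^q),$$
with maximal ideal $\mm=(x_1,\dots,x_m)$. For $a\geq0$ let $\cK(a)$ be the
Koszul complex of $x_1^a,\dots,x_m^a$ over $R$. Its basis elements $e_J$ are
indexed by the subsets $J\subseteq\{1,\dots,m\}$. We put $x_J=\prod_{i\in J}x_i$.

Let $\cF$ be the minimal free resolution of $\FF_p$, the tensor product of $m$
periodic resolutions. It has a basis $f_\nu$, $\nu\in\ZZ_{\geq0}^m$, with
$$\partial f_\nu=\sum_{i:\ \nu_i>0}\pm x_i^{\eta(\nu_i)}f_{\nu-1_i},$$
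where $\eta(t)=1$ for $t$ odd and $\eta(t)=q-1$ for $t$ even. We write $f_J$ for
$f_\nu$ when $\nu$ is the indicator function of $J$.

The proof of the next lemma adapts Hochster's canonical element argument
\cite{Ho}. Related inequalities for Loewy lengths appear in \cite{AP,ABIM}.

\begin{lemma}
\label{lem:Koszul}
Let $\cC$ be a chain complex of free $R$-modules in nonnegative degrees, with
$H_0(\cC)\neq0$ and $\sum_i\dim H_i(\cC)<q$. Then $\cC_m\neq0$.
\end{lemma}

\begin{proof}
Let $h_i=\dim H_i(\cC)$, so that $\mm^{h_i}H_i(\cC)=0$, and let
$a_j=h_0+\dots+h_{j-1}$. Choose an $R$-linear map $\epsilon:H_0(\cC)\to\FF_p$
and an element $c\in\cC_0$ with $\epsilon[c]=1$.

By induction on $j\leq m$ we construct maps $\phi:\cK(a_j)_i\to\cC_i$, for
$i\leq j$, which commute with the differentials and send $e_\emptyset$ to $c$.
The case $j=0$ is trivial. Given $\phi$ for some $j<m$, compose it with the
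chain map
$$\cK(a_{j+1})\to\cK(a_j),\qquad e_J\mapsto x_J^{h_j}e_J.$$
If $|J|=j+1$, the composition sends $\partial e_J$ to $x_J^{h_j}$ times a
$j$-cycle, hence to a boundary. So it extends to degree $j+1$. For $j=m$ we
obtain a chain map $\phi:\cK(a)\to\cC$, where $a=a_m$ satisfies
$1\leq a\leq q-1$.

Lift $\epsilon$ to a chain map $\psi:\cC\to\cF$, and define a chain map
$\iota:\cK(a)\to\cF$ by $\iota(e_J)=x_J^{a-1}f_J$. Both $\iota$ and $\psi\phi$
lift the augmentation $R\to\FF_p$, so $\iota-\psi\phi=\partial h+h\partial$ for
some homotopy $h$.

Suppose that $\cC_m=0$, and let $J=\{1,\dots,m\}$. Then
$$x_J^{a-1}f_J=\partial h(e_J)+h(\partial e_J).$$
The coefficient of $f_J$ in any boundary lies in
$(x_1^{q-1},\dots,x_m^{q-1})$. The coefficient of $f_J$ in $h(\partial e_J)$
lies in $(x_1^a,\dots,x_m^a)$. Since $a\leq q-1$, we get
$(x_1\cdots x_m)^{a-1}\in(x_1^a,\dots,x_m^a)$, which is false.
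\end{proof}

Suppose that $A$ acts freely on a nonempty Hausdorff space $Y$ with
$b_p(Y)<\infty$. Consider the complex of global sections of the Godement
resolution of $\FF_p$ on $Y$. Each term is a product over the points of $Y$, so
it is a coinduced, hence free, $R$-module. Since $Y\to Y/A$ is a covering, the
subcomplex of invariants computes $H^*(Y/A;\FF_p)$. Dualize over $\FF_p$ and
pass to a minimal model, that is, one whose differential vanishes modulo $\mm$.
The result is a complex $\cC(Y)$ of finitely generated free $R$-modules in
nonnegative degrees, with
$$H_i(\cC(Y))=H^i(Y;\FF_p)^*,\qquad \cC(Y)_i\otimes_R\FF_p=H^i(Y/A;\FF_p)^*.$$
If $Y$ is a manifold, we may use the minimal model of its singular chain complex
instead. Lemma \ref{lem:Koszul} now gives the following.

\begin{proposition}
\label{prop:free}
If $A=(\ZZ/q)^m$ acts freely on a nonempty Hausdorff space $Y$ with $b_p(Y)<q$,
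then $H^m(Y/A;\FF_p)\neq0$.
\end{proposition}

The extremal case is handled by a passage to the limit, similar to the patching
of complexes in \cite{CG}. Let $s_1,\dots,s_m$ be the standard basis of
$H^1(A;\FF_p)$, and let $s_J=\prod_{i\in J}s_i$.

\begin{proposition}
\label{prop:extremal}
Let $X$ be a closed connected $n$-manifold. Suppose that the groups
$A_j=(\ZZ/q_j)^n$ act freely on $X$, where $q_j$ is a power of a prime $p_j$ and
$q_j\to\infty$. For infinitely many $j$, the pullbacks of the $2^n$ classes
$s_J$ form a basis of $H^*(X/A_j;\FF_{p_j})$.
\end{proposition}

\begin{proof}
Let $b=\max_pb_p(X)$, and let $\cC^j$ be the complex $\cC(X)$ over the group
algebra $R_j$ of $A_j$. It is concentrated in degrees $0,\dots,n$. Its ranks are
bounded independently of $j$ by the Cartan--Leray spectral sequence, so we may
assume that they do not depend on $j$. We note three properties.
\begin{enumerate}
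\item $\cC^j_0=R_j$ and $\partial\cC^j_1=\mm$, since $X$ is connected and
$\cC^j$ is minimal.
\item Multiplication by each $x_i^b$ is nullhomotopic. Indeed, if $y_t$
annihilates $H_t(\cC^j)$ for each $t$, then $\prod_ty_t$ acts as zero on $\cC^j$
in the derived category, by induction on the truncations.
\item Let $\psi_j:\cC^j\to\cF$ lift the identity of $\FF_{p_j}$. Let
$\chi_j:\cC^j\to\cK(1)$ be its composition with the projection that sends $f_J$
to $e_J$ and the remaining $f_\nu$ to $0$. Then $\chi_j$ commutes with the
differentials modulo $\mm^{q_j-1}$.
\end{enumerate}

Choose a nonprincipal ultrafilter $\cU$, and let $K=\prod_j\FF_{p_j}/\cU$.
Taking the class in $K$ of each coefficient defines a map
$$\prod_jR_j\to\Lambda:=K[[x_1,\dots,x_n]].$$
It is a ring homomorphism because $q_j\to\infty$. Apply it to the matrices of
the differentials, of the homotopies in (2), and of the maps $\chi_j$. We obtain
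a minimal complex $\hat\cC$ of finite free $\Lambda$-modules in degrees
$0,\dots,n$, and a chain map $\hat\chi$ from $\hat\cC$ to the Koszul complex of
$x_1,\dots,x_n$ over $\Lambda$.

By (1), $H_0(\hat\cC)=K$. By (2), the homology of $\hat\cC$ has finite length.
Since $\Lambda$ has depth $n$, the acyclicity lemma of Peskine and Szpiro
\cite{PS} shows that $\hat\cC$ is exact in positive degrees. Thus $\hat\chi$ is
a map between minimal free resolutions of $K$ which lifts the identity, so it is
an isomorphism. It follows that $\chi_j\otimes\FF_{p_j}$ is an isomorphism for
all $j$ in a member of $\cU$.

Finally, $\psi_j\otimes\FF_{p_j}$ is the natural map
$H_*(X/A_j;\FF_{p_j})\to H_*(A_j;\FF_{p_j})$, and the coordinate function of
$f_J$ is $\pm s_J$. The proposition follows by duality.
\end{proof}

\section{Sections of finite $p$-groups}
\label{s:sections}

For a finite $p$-group $P$ we abbreviate $\rho_k(P)=\rk_{p^k}P$. This is a
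nonincreasing function of $k$, and $\rho_1(P)=\rk P$.

\begin{lemma}
\label{lem:sections}
Let $P$ be a finite $p$-group and let $k\geq1$.
\begin{enumerate}
\item If $P'\leq P$ has index at most $p^j$, then
$\rho_{k+j}(P)\leq\rho_k(P')$.
\item If $H\lhd P$, then $\rho_{2k-1}(P)\leq\rho_k(H)+\rho_k(P/H)$.
\item If $\rk P\leq r$, then $P$ has a subgroup of rank at most $\rho_k(P)$
whose index is bounded in terms of $p$, $k$ and $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $S=U/N\simeq(\ZZ/p^{k+j})^m$ with $U\leq P$, then the image of $U\cap P'$
in $S$ contains $p^jS\simeq(\ZZ/p^k)^m$.

(2) Let $S=U/N\simeq(\ZZ/p^{2k-1})^m$, and let $S'$ be the image of $U\cap H$.
Then $S'$ is a section of $H$ and $S/S'$ is a section of $P/H$. In a suitable
basis of $S$ we have $S'=\bigoplus_ip^{a_i}\ZZ/p^{2k-1}\ZZ$. For each $i$,
either $a_i\geq k$ or $2k-1-a_i\geq k$.

(3) We use the theory of powerful groups \cite[Proposition 1.16 and Theorems
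2.7, 2.9, 2.13]{DDMS}. There is a powerful subgroup $P_0\leq P$ of index bounded
in terms of $p$ and $r$. The groups $P_i=P_0^{p^i}$ are powerful, and they
satisfy $\Phi(P_i)=P_{i+1}$, $P_i^{p^j}=P_{i+j}$ and $[P_i,P_i]\leq P_{2i+1}$.
The rank of $P_i$ equals $d_i:=\dim P_i/P_{i+1}$.

The group $P_k/P_{2k}$ is abelian of exponent dividing $p^k$, and its subgroup
of $p^{k-1}$-th powers is $P_{2k-1}/P_{2k}$. Hence it contains
$(\ZZ/p^k)^{d_{2k-1}}$. So $\rk P_{2k-1}\leq\rho_k(P)$, while
$[P_0:P_{2k-1}]\leq p^{r(2k-1)}$.
\end{proof}

\begin{lemma}
\label{lem:free-sections}
Given $n$, $b$ and $r$, there is a number $B$ with the following property. Let a
finite $p$-group $Q$ of rank at most $r$ act freely on a connected
$\FF_p$-cohomology manifold $F$ of dimension $f\leq n$, which is a closed subset
of a manifold and satisfies $b_p(F)\leq b$. If $p^k>B$, then $\rho_k(Q)\leq f$.
\end{lemma}

\begin{proof}
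Let $N\leq Q$. Every finite $\FF_p[N]$-module has a filtration with trivial
quotients, so the Cartan--Leray spectral sequence gives
$$b_p(F/N)\leq b\sum_{i\leq n}\dim H^i(N;\FF_p).$$
By Theorem \ref{thm:Symonds}, the right hand side is at most a number $B$ that
depends only on $n$, $b$ and $r$.

Suppose that $p^k>B$ and that $U/N\simeq(\ZZ/p^k)^m$ with $U\leq Q$ and
$m\geq1$. Then $U/N$ acts freely on $F/N$. Proposition \ref{prop:free} gives
$H^m(F/U;\FF_p)\neq0$, so $m\leq f$.
\end{proof}

\section{The action on abelian normal subgroups}
\label{s:unipotent}

We write abelian groups additively, and $A[e]$ is the subgroup of $A$ killed by
$e$. The purpose of this section is to prove the following.

\begin{proposition}
\label{prop:unipotent}
For each $n$ there is an integer $N$ with the following property. For every
connected $n$-manifold $X$ with finitely generated homology there is an integer
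$e\geq1$ such that
$$e\,I^NA=0$$
whenever
\begin{itemize}
\item $P$ is a finite $p$-group that acts freely on $X$ and trivially on
$H^*(X;\ZZ)$, and $I$ is the augmentation ideal of $\ZZ[P]$;
\item $A\simeq(\ZZ/p^k)^r$ is a normal subgroup of $P$, with $r\leq n$;
\item either $p\nmid e$, or $P$ centralizes $A[p^2]$.
\end{itemize}
\end{proposition}

The proof compares eigenvalues in the Cartan--Leray spectral sequence, an idea
used in \cite{CPS2} for automorphisms of order prime to $p$. For
$\nu\in\ZZ_{\geq0}^r$ put $|\nu|=\sum_i\nu_i$ and
$$w_\nu=\prod_iz_i^{\lceil\nu_i/2\rceil},\qquad
\Delta_\nu=\prod_{|\nu'|\leq|\nu|-2}(w_\nu-w_{\nu'}).$$
These are elements of $\ZZ[z_1^{\pm1},\dots,z_r^{\pm1}]$.

\begin{lemma}
\label{lem:weights}
There are positive integers $M,N_0,e_0$, depending only on $n$, such that for
all $i\leq r\leq n$ the element $e_0(z_i^M-1)^{N_0}$ lies in the ideal generated
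by the $\Delta_\nu$ with $|\nu|>n$.
\end{lemma}

\begin{proof}
Let $z\in(\CC^*)^r$ have a coordinate which is not a root of unity. There is a
morphism $\omega:\langle z_1,\dots,z_r\rangle\to\ZZ$ such that
$L:=\max_i\omega(z_i)$ is positive. Define
$$\varepsilon(\nu)=\omega(w_\nu(z))-L|\nu|/2.$$
Adding $2$ to $\nu_i$ changes $\varepsilon$ by $\omega(z_i)-L$. This is never
positive, and it is zero for some $i$. So $\varepsilon$ has a maximum, and the
maximum is attained at some $\nu$ with $|\nu|>n$. If $w_{\nu'}(z)=w_\nu(z)$ with
$|\nu'|<|\nu|$, then $\varepsilon(\nu')>\varepsilon(\nu)$, which is impossible.
Hence $\Delta_\nu(z)\neq0$.

The zero set of the ideal in $(\CC^*)^r$ therefore consists of torsion points.
Being algebraic and countable, it is finite, so all $z_i^M-1$ vanish on it for
some $M$. Now apply the Nullstellensatz over $\QQ$ and clear denominators.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unipotent}]
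Let $\tau$ be the order of the torsion subgroup of $H^*(X;\ZZ)$. Put $q=p^k$ and
$e_1=e_0\tau^nM^{N_0}$. The integer $e$ will be a multiple of $e_1$. Fix
$g\in P$, and lift its action on $A$ to an integer matrix $\gamma$. If $p\mid M$
we can and do choose $\gamma\equiv1$ modulo $p^2$. Let
$\lambda=(\lambda_1,\dots,\lambda_r)$ be the eigenvalues of $\gamma$ in
$\overline\QQ_p$, and normalize the valuation by $v(p)=1$. Since the order of
$g$ is a power of $p$, we have $v(\lambda_i-1)>0$.

Identify $A$ with the $q$-torsion of $T^r$. The Serre spectral sequence of
$T^r/A\to BA\to BT^r$ with coefficients in $\ZZ/q$ degenerates, because the
transgression is multiplication by $q$. It is natural with respect to $\gamma$.
So $H^s(A;\ZZ/q)$ has an invariant filtration whose graded module is free over
$\ZZ/q$, and $g$ acts on the latter as the reduction of the integer matrix
$$\gamma_s=\bigoplus_{a+2b=s}\Lambda^a\gamma^{t}\otimes S^b\gamma^{t}.$$
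The eigenvalues of $\gamma_s$ are the numbers $w_\nu(\lambda)$ with $|\nu|=s$.
If $\Phi_s$ is the characteristic polynomial of $\gamma_s$, then $\Phi_s(g)$
annihilates $H^s(A;\ZZ/q)$.

Consider the spectral sequence
$$E_2^{s,t}=H^s(A;H^t(X;\ZZ/q))\Longrightarrow H^{s+t}(X/A;\ZZ/q),$$
on which $g$ acts. By universal coefficients, $H^t(X;\ZZ/q)$ has a free
$\ZZ/q$-submodule with trivial action such that the quotient is killed by
$\tau$. Hence $\tau\Phi_s(g)$ annihilates $E_2^{s,t}$. For $D>n$ we have
$E_\infty^{D,0}=0$. So $H^D(A;\ZZ/q)$ has a filtration whose quotients are
subquotients of the groups $E_2^{D-t-1,t}$, $1\leq t\leq n$. It is therefore
annihilated by $\tau^n\prod_{s\leq D-2}\Phi_s(g)$. Consequently the integer
matrix $\tau^n\prod_{s\leq D-2}\Phi_s(\gamma_D)$ is divisible by $q$. Looking at
its eigenvalues, we find that
$$v(\tau^n\Delta_\nu(\lambda))\geq k\qquad\text{whenever }|\nu|>n.$$

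By Lemma \ref{lem:weights}, $v(e_0\tau^n)+N_0\,v(\lambda_i^M-1)\geq k$. Either
$p\nmid M$ or $v(\lambda_i-1)\geq2$, and in both cases
$v(\lambda_i^M-1)=v(M)+v(\lambda_i-1)$. Thus
$$N_0\,v(\lambda_i-1)\geq k-v(e_1).$$
Let $h$ be the least nonnegative integer with $N_0h\geq k-v(e_1)$. Then
$h\leq k$, and the integer $\tr\gamma-r$ is divisible by $p^h$.

This holds for every $g\in P$, so each element of $I$ acts with trace zero on
the free $\ZZ/p^h$-module $A/p^hA$. By Newton's identities and the
Cayley--Hamilton theorem, $n!\,y^n$ annihilates $A/p^hA$ for every $y\in I$. The
Nagata--Higman theorem \cite{Hi} says that, over $\QQ$, the identity $y^n=0$
implies the identity $y_1\cdots y_{2^n}=0$. Clearing denominators, we obtain an
integer $e_2\geq1$, depending only on $n$, such that
$e_2I^{2^n}A\subseteq p^hA$. Iterating this inclusion $N_0$ times gives
$$e_1e_2^{N_0}I^{2^nN_0}A\subseteq e_1p^{N_0h}A=0.$$
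So we may take $N=2^nN_0$ and $e=e_1e_2^{N_0}$.
\end{proof}

\section{Twisted symmetries of free torus actions}
\label{s:twisted}

The Heisenberg examples of \cite{CPS1,CPS2} are related to the following fact.
The torus $T^2$ acts freely on $S^1\times S^3$, and the map
$(\theta,y)\mapsto(\theta,\theta y)$ is homotopic to the identity while twisting
the action by a Jordan block of size two. We show that blocks of any size can
occur.

\begin{proposition}
\label{prop:twisted}
For each $c\geq2$ there are a finite complex $B$, a principal $T^c$-bundle
$Y\to B$ with $Y$ connected, an automorphism $\alpha\in\GL(c,\ZZ)$ of $T^c$, and
a map $\phi:Y\to Y$, such that:
\begin{enumerate}
\item over $\QQ$, $\alpha$ is a single unipotent Jordan block;
\item $\phi(ty)=\alpha(t)\phi(y)$ for all $t\in T^c$ and $y\in Y$;
\item $\phi$ is homotopic, nonequivariantly, to the identity.
\end{enumerate}
\end{proposition}

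\begin{proof}
Let $S=\QQ[t_1,\dots,t_c]$ with $\deg t_i=2$. Let $\delta$ be the derivation
given by $\delta t_1=0$ and $\delta t_i=t_{i-1}$ for $i>1$. It is nilpotent on
each homogeneous component.

We choose homogeneous elements $f_i\in S$, of degrees $d_i$, inductively.
Suppose that the ideal $J=(f_1,\dots,f_{i-1})$ is $\delta$-invariant. If $S/J$
is finite dimensional, we stop. Otherwise $S/J$ is nonzero in every nonnegative
even degree. Pick an even number
$$d_i>2+d_1+\dots+d_{i-1},$$
and an element $f_i$ of degree $d_i$ whose class in $S/J$ is nonzero and is
killed by $\delta$. Then $(f_1,\dots,f_i)$ is $\delta$-invariant. Since $S$ is
Noetherian, the process stops after some number $m$ of steps. We can write
$$\delta f_i=\sum_{j<i}a_{ij}f_j$$
with $a_{ij}\in S$ homogeneous of degree $d_i-d_j$.

Consider the simply connected minimal Sullivan algebra
$$\cM=S\otimes\Lambda(u_1,\dots,u_m),\qquad \deg u_i=d_i-1,\qquad dt_i=0,\qquad
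du_i=f_i.$$
Its cohomology is a finitely generated module over $S/(f_1,\dots,f_m)$, so it is
finite dimensional. Hence $\cM$ is the minimal model of a simply connected
finite complex $B$ (see \cite[Theorem 9.11 and \S17]{FHT}).

Extend $\delta$ to $\cM$ by $\delta u_i=\sum_{j<i}a_{ij}u_j$. This is a locally
nilpotent derivation of degree zero which commutes with $d$. So $\exp\delta$
defines a unipotent element of $\cE(B_\QQ)$. An arithmetic subgroup contains a
positive power of any unipotent rational element. By Theorem \ref{thm:SW}, there
is therefore a homotopy equivalence $\psi:B\to B$ that induces $\exp(l\delta)$
on $H^2(B;\QQ)$, for some $l\geq1$.

The group $H^2(B;\ZZ)$ is free of rank $c$. Let $Y\to B$ be the principal
$T^c$-bundle whose Chern classes form a basis of it. The bundle $\psi^*Y$ is
obtained from $Y$ by the automorphism $\alpha$ of $T^c$ dual to $\psi^*$. So
$\psi$ lifts to a homotopy equivalence $\phi:Y\to Y$, and (1) and (2) hold.

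We claim that $\cE(Y)$ is finite. The space $Y$ is simply connected and has the
homotopy type of a finite complex. The group $\pi_2(Y)$ is finite, and
$\pi_i(Y)=\pi_i(B)$ for $i\geq3$. So the minimal model of $Y$ is freely
generated by odd classes $u_1,\dots,u_m$ of the same degrees as above. Since
$\deg u_i>\sum_{j<i}\deg u_j$, every automorphism of this model multiplies each
$u_i$ by a scalar. For an automorphism induced by an element of $\cE(Y)$ these
scalars are $\pm1$, because the homotopy groups of $Y$ are finitely generated.
Thus $\cE(Y)$ has finite image in $\cE(Y_\QQ)$, and the claim follows from
Theorem \ref{thm:SW}.

Replacing $\phi$ and $\alpha$ by a suitable positive power, we obtain (3) and
keep (1) and (2).
\end{proof}

\section{Proofs of the theorems}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:abelian}}
\label{ss:abelian}
We may assume that $X$ has no boundary. Let $A=(\ZZ/q)^m$, and let $E$ be
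maximal among the subgroups of $A[p]$ that have a fixed point. Put $s=\rk E$.
Choose a subgroup $A'\simeq(\ZZ/q)^{m-s}$ of $A$ with $A'\cap E=0$. The action
of $A'$ on $X^E$ is free, since a nontrivial stabilizer would contain an element
of order $p$ outside $E$.

At any point of $X^E$, the representation $V$ of Lemma \ref{lem:linear} gives a
faithful action of $E$ on $V/V^E$. Hence every component of $X^E$ has dimension
at most $n-s$. If $m=s$, this already gives $m\leq n$. If $m>s$, then
$b_p(X^E)\leq b_p(X)<q$, and Proposition \ref{prop:free} gives
$H^{m-s}(X^E/A';\FF_p)\neq0$. Therefore $m-s\leq n-s$. \qed

\subsection{Proof of Theorem \ref{thm:stabilizers}}
Assume again that $X$ has no boundary. Let $b=\max_pb_p(X)$. Let $r$ and $C_1$
be given by parts (2) and (3) of Theorem \ref{thm:tools}, and let $B$ be given
by Lemma \ref{lem:free-sections}.

There is a number $J$, depending only on $n$, such that for $d\leq n$ every
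finite subgroup of $\GL(d,\RR)$ has a subgroup of index at most $J$ and rank at
most $d/2$. This follows from Jordan's theorem, since a finite abelian subgroup
of $\GL(d,\RR)$ embeds in $T^a\times\{\pm1\}^{d-2a}$ for some $a\leq d/2$. Put
$$L=\max\{B,\ J,\ C_1^2b\},\qquad C=L^3.$$

Let a $p$-group $P$ act effectively on $X$, and let $x\in X$. Define $j\geq0$ by
$p^j\leq L<p^{j+1}$. A subgroup of a $p$-group whose index is at most $L$ has
index at most $p^j$.

Choose $P_1\leq P$ of index at most $C_1$ whose action has at most $C_1$
stabilizers. Let $H$ be a maximal stabilizer of this action containing
$P_x\cap P_1$. Let $F$ be a component of $X^H$, of dimension $f$. The group
$P_1$ permutes the pairs formed by a stabilizer and a component of its fixed
point set, and there are at most $C_1b$ such pairs. So the subgroup
$P_2\leq P_1$ which normalizes $H$ and preserves $F$ satisfies $[P:P_2]\leq L$.

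By maximality of $H$, the group $P_2/H$ acts freely on $F$. Lemma
\ref{lem:free-sections} gives
$$\rho_{j+1}(P_2/H)\leq f.$$
By Lemma \ref{lem:linear}, $H$ embeds in $\GL(n-f,\RR)$. So the choice of $J$
and Lemma \ref{lem:sections}(1) give
$$\rho_{j+1}(H)\leq(n-f)/2.$$
We also have $[P_x:P_x\cap H]\leq C_1$. Parts (1) and (2) of Lemma
\ref{lem:sections} now yield
\begin{align*}
\rho_{3j+1}(P)&\leq\rho_{2j+1}(P_2)\leq f+(n-f)/2,\\
\rho_{2j+1}(P_x)&\leq\rho_{j+1}(P_x\cap H)\leq(n-f)/2.
\end{align*}
If $p^k>C$, then $k\geq3j+1$. Adding the two lines gives
$\rho_k(P)+\rho_k(P_x)\leq n$. \qed

\subsection{Proof of Theorem \ref{thm:rank}}
By Theorem \ref{thm:tools}(4) it suffices to consider a nilpotent group $G$. Let
$C$ be the constant of Theorem \ref{thm:stabilizers}, and let $P$ be the Sylow
$p$-subgroup of $G$.

If $p>C$, then $\rk P=\rho_1(P)\leq n$. If $p\leq C$, let $k$ be minimal with
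$p^k>C$. Then $\rho_k(P)\leq n$. By Theorem \ref{thm:tools}(2) and Lemma
\ref{lem:sections}(3), $P$ has a subgroup of bounded index and rank at most $n$.

Replace each Sylow subgroup with $p\leq C$ by such a subgroup. The resulting
subgroup of $G$ has bounded index. Its rank is the maximum of the ranks of its
Sylow subgroups, so it is at most $n$. \qed

\subsection{Proof of Theorem \ref{thm:equality}}
There are effective actions of $A=(\ZZ/q)^n$ on $X$ for arbitrarily large prime
powers $q=p^k$. A subgroup of index at most $C$ in $A$ contains $(\ZZ/q')^n$ for
some $q'\geq q/C$, so we are free to pass to subgroups of bounded index.

Suppose first that $X$ is orientable. We may assume that the actions preserve
the orientation and are trivial on $H_*(X;\ZZ)$. Apply the argument of
Subsection \ref{ss:abelian} with $m=n$, after attaching an open collar to
$\partial X$. Some component of $X^E$ must have dimension exactly $n-s$, so
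$E\simeq(\ZZ/p)^s$ acts faithfully on the $s$-dimensional space $V/V^E$. If
$s>0$, this forces $p=2$, and some involution in $E$ acts on $V$ as a
reflection. Its fixed point set in $X$ then has a component of codimension one,
which is impossible for an orientation preserving involution \cite{Br1}.

So $s=0$. The action is free, and $M=X/A$ satisfies $H^n(M;\FF_p)\neq0$. In
particular $X$ is closed. By Proposition \ref{prop:extremal}, we can choose the
action so that the classes $s_J$ form a basis of $H^*(M;\FF_p)$, and so that
$q\geq3$ exceeds the order of the torsion of $H_1(X;\ZZ)$.

Consider the exact sequence
$$H_2(M;\ZZ/q)\to H_2(A;\ZZ/q)\to H_1(X;\ZZ/q)_A.$$
The first group is generated by $\dim H_2(M;\FF_p)=\binom n2$ elements. The
second is a free $\ZZ/q$-module of rank $n+\binom n2$. Hence $(\ZZ/q)^n$ is a
section of $H_1(X;\ZZ)$, and the choice of $q$ gives $b_1(M)=b_1(X)\geq n$.
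Since $\dim H_1(M;\FF_p)=n$, the group $H_1(M;\ZZ)$ has rank $n$ and no
$p$-torsion. The classes $s_i$ therefore lift to classes
$\sigma_i\in H^1(M;\ZZ)$, and $\sigma_1\cdots\sigma_n\neq0$ in
$H^n(M;\ZZ)\simeq\ZZ$. So $M$, and hence $X$, admits a map of nonzero degree to
$T^n$.

Suppose now that $X$ is not orientable. The actions lift to orientation
preserving actions on the orientation cover $X'$ which commute with the deck
involution $\iota$. Apply the preceding argument to $X'$, and let $M=X'/A$. The
surjection $H_1(M;\ZZ)\to A$ is $\iota$-invariant. It identifies $A$ with the
reduction modulo $q$ of $H_1(M;\ZZ)/\mathrm{torsion}$. An integer matrix of
finite order that is congruent to the identity modulo $q\geq3$ is the identity.
So $\iota$ fixes each $\sigma_i$, and hence fixes $\sigma_1\cdots\sigma_n$. This
is absurd, since $\iota$ reverses the orientation of $M$.

Thus $X$ is closed and orientable, and it has a map of nonzero degree to $T^n$.
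For such manifolds, \cite[Theorem 1.3 and Corollary 1.6]{M2} state that
$\discsym(X)=n$ implies the following: $H^*(X;\ZZ)\simeq H^*(T^n;\ZZ)$ as rings,
the universal abelian cover is acyclic, and $X$ is homeomorphic to $T^n$ if
$\pi=\pi_1(X)$ is virtually solvable.

Finally, let $\pi'\lhd\pi$ have finite index, and let $X''\to X$ be the
corresponding cover. By \cite[Theorem 1.12]{M2} we have $\discsym(X'')\geq n$,
so all the above applies to $X''$. The map $H_1(X'';\ZZ)\to H_1(X;\ZZ)$ is a map
between copies of $\ZZ^n$ with finite cokernel, so it is injective. This means
that $[\pi',\pi']=\pi'\cap[\pi,\pi]$. The finite group $[\pi,\pi]/[\pi',\pi']$
acts freely on the universal abelian cover of $X''$, which is acyclic. By
Smith's fixed point theorem this group is trivial. Hence $\pi/\pi'$ is abelian.
If $\pi$ is residually finite, it follows that $\pi$ is abelian, and so $X$ is
homeomorphic to $T^n$. \qed

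\subsection{Proof of Theorem \ref{thm:class}}
We first treat free actions. By Theorem \ref{thm:rank} and Theorem
\ref{thm:tools}(1), it suffices to consider a nilpotent group of rank at most
$n$ that acts trivially on $H^*(X;\ZZ)$. Let $P$ be its Sylow $p$-subgroup, and
let $N$ and $e$ be as in Proposition \ref{prop:unipotent}.

Let $A_0$ be a maximal abelian normal subgroup of $P$. It is its own
centralizer. Let $P'\geq A_0$ be the centralizer in $P$ of $A_0[e^{n+2}]$. The
latter group has bounded order and is trivial if $p\nmid e$. So $[P:P']$ is
bounded, and $P'=P$ if $p\nmid e$. It is therefore enough to bound the class of
$P'$ in terms of $n$.

Let $p^{k_1}<\dots<p^{k_l}$ be the distinct orders of the cyclic factors of
$A_0$, so that $l\leq n$, and put $k_0=0$. Multiplication by $p^{k_{i-1}}$
identifies $A_0[p^{k_i}]/A_0[p^{k_{i-1}}]$, equivariantly, with a normal
subgroup of $P'$ that is free over $\ZZ/p^{k_i-k_{i-1}}$. Let $I$ be the
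augmentation ideal of $\ZZ[P']$. Applying Proposition \ref{prop:unipotent} to
each of these subgroups, we get $e^nI^{nN}A_0=0$. Since $P'$ centralizes
$A_0[e^n]$, it follows that
$$I^{nN+1}A_0=0.$$
The group $P'/A_0$ acts faithfully on $A_0$ and stabilizes a series of length
$nN+1$. By Kaloujnine's theorem its class is at most $nN$. Hence the class of
$P'$ is at most $2nN+1$.

Now let $X$ be smooth and compact. A smooth effective action of a finite group
on $X$ lifts to a free action on the frame bundle. This is a manifold of
dimension $n+n^2$, with finitely generated homology and at most two components.
Apply the free case to one component and to the subgroup that preserves it. \qed

\subsection{Proof of Theorem \ref{thm:examples}}
Take $B$, $Y$, $\alpha$ and $\phi$ from Proposition \ref{prop:twisted}. Let
$p\geq c$ be a prime so large that $\alpha$ acts on $A=T^c[p]$ as a single
Jordan block. Then $\alpha^p$ is the identity on $A$. Define
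$$Z=(Y\times[0,1]\times\ZZ/p)\big/\,(y,1,j)\sim(\phi(y),0,j+1).$$
For $t\in A$ put $t(y,s,j)=(\alpha^j(t)y,s,j)$, and put
$\sigma(y,s,j)=(y,s,j+1)$. These formulas are compatible with the
identifications, and $\sigma^{-1}t\sigma=\alpha(t)$. They define a free action
of $G=G_{c,p}$ on $Z$.

Since $\phi$ is homotopic to the identity, $Z$ is homotopy equivalent to
$Y\times S^1$. The quotient $Z/G$ is the mapping torus of a self-map of $Y/A$,
which is a $c$-torus bundle over $B$. So $Z/G$ is homotopy equivalent to a
finite simplicial complex of dimension at most $\dim B+c+1$. The corresponding
cover is a finite free $G$-complex of the same dimension, homotopy equivalent to
$Y\times S^1$.

Let $L_p$ be the join of $\ell+1$ copies of this cover, with the diagonal action
of $G$. The action is free. The complex $L_p$ is homotopy equivalent to a fixed
finite $\ell$-connected complex $L$, a model of the join of $\ell+1$ copies of
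$Y\times S^1$. Choose $D\geq\ell+2$, independent of $p$, which bounds the
dimensions of $L$ and of all the $L_p$.

Triangulate $L_p/G$, embed it in $\RR^{2D+2}$, and take a smooth regular
neighbourhood. Let $W_p$ be the $G$-cover of this neighbourhood corresponding to
$L_p\to L_p/G$. Then $W_p$ is a compact parallelizable manifold of dimension
$2D+2$, homotopy equivalent to $L$, with a free smooth action of $G$. By general
position the inclusion $\partial W_p\subset W_p$ is $(D+1)$-connected, so
$\partial W_p$ is $\ell$-connected. The homotopy equivalence $L\to W_p$ is
simple because $L$ is simply connected. Thus $W_p$ is a thickening of $L$ in the
sense of Wall.

Thickenings of dimension at least $\max\{6,2D+1\}$ of a complex of dimension at
most $D$ are classified by their stable tangent bundles
\cite[Proposition 5.1]{Wa}. Hence all the $W_p$ are diffeomorphic to one
manifold $W$. The closed $\ell$-connected manifold $\partial W$ supports a free
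smooth action of $G_{c,p}$ for every sufficiently large $p$. \qed

\end{document}
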